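\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hs}{\mathcal H^s}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}

\title{The Hausdorff density conjecture and antipodal pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Hausdorff density conjecture predicts that a subset of a metric space whose $s$-dimensional Hausdorff measure is positive, finite, and has density $1$ almost everywhere must have integer dimension and be rectifiable. It holds for $s\le 1$, and Bate has shown that it fails for $s=2$. We prove it in every metric space for $1<s<s_0=1.4388\ldots$. In fact we bound the lower density of such sets by an explicit constant smaller than $1$ which depends only on $s$. The proof uses the strict convexity of $r\mapsto r^s$ to find two pairs of nearly antipodal points in a special position, and then shows that balls centered at these points carry too much mass. The range $s_0\le s<2$ is left open.
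\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This note is concerned with the following conjecture, in the form discussed by Julia and Merlo \cite{JM}.

\begin{conjecture}\label{c:density}
Let $s>0$ and let $E$ be a subset of a metric space with $0<\Hs(E)<\infty$. If
\[
\lim_{r\downarrow0}\frac{\Hs(E\cap B_r(x))}{(2r)^s}=1\qquad\text{for $\Hs$-a.e. $x\in E$,}
\]
then $s$ is an integer and $E$ is countably $s$-rectifiable.
\end{conjecture}

Here $B_r(x)$ is the open ball, and $\Hs$ is defined through the sums $\sum_i(\diam U_i)^s$, with no normalizing factor. We write $\Theta^s_*(E,x)$ for the lower limit of the ratio above. If $s$ is not an integer, the conjecture says that no such set $E$ exists. We quantify this as follows.

\begin{definition}\label{d:sigma}
Let $\bar\sigma(s)$ be the smallest number $\sigma$ with the following property.
\begin{itemize}
\item[(D)] In every metric space, every set $E$ with $\Hs(E)<\infty$ satisfies $\Theta^s_*(E,x)\le\sigma$ for $\Hs$-a.e. $x\in E$.
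\end{itemize}
\end{definition}

Thus $\bar\sigma(s)<1$ implies Conjecture \ref{c:density} in dimension $s$. For $s>1$ set
\begin{equation}\label{e:kappa}
\kappa_s:=\Big(3\big(\tfrac23\big)^q+2\big(\tfrac12\big)^q\Big)^{1/q},\qquad\text{where } q=\frac{s}{s-1},
\end{equation}
and let $s_0=1.4388\ldots$ be the unique $s>1$ with $\kappa_s=1$. We have $\kappa_s<1$ exactly when $s<s_0$. Our main result is the following.

\begin{theorem}\label{t:main}
If $1<s<s_0$, then
\[
\bar\sigma(s)\le 1-\frac{(s-1)(1-\kappa_s)^2}{32}<1 .
\]
\end{theorem}

In Euclidean spaces Conjecture \ref{c:density} is a theorem of Besicovitch \cite{Bes28,Bes38}, Marstrand \cite{Mar61,Mar64} and Mattila \cite{Mat}, which Preiss \cite{Pre} extended to all measures with positive and finite density. Kirchheim \cite{Kir} proved that rectifiable sets have density $1$ in every metric space. Julia and Merlo \cite{JM} proved the conjecture in homogeneous groups with a smooth-box norm, and Del Nin and Merlo \cite{DM} proved the integrality of $s$ for all norms in the plane.

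In arbitrary metric spaces the following is known. For $0<s<1$ no nonzero measure has positive and finite $s$-density almost everywhere, by an argument of Marstrand \cite{Mar54,Mar64} (see \cite[Section 1]{Bat} and \cite[Remark 2.17]{DM}). For $s=1$, Preiss and Ti\v{s}er \cite{PT} showed that lower density larger than $\frac{2+\sqrt{46}}{12}$ almost everywhere implies rectifiability. See \cite{DGMV} for a better constant, and \cite{WZ} for the sharp one in Hilbert spaces. On the other hand, Bate \cite{Bat} disproved the conjecture for $s=2$, and hence for all integers $s\ge2$. Below dimension $2$ this leaves the interval $1<s<2$, and we know of no published result for general metric spaces at any of these values. Together with the cases $s\le1$, Theorem \ref{t:main} gives:

\begin{corollary}\label{c:main}
Conjecture \ref{c:density} holds for every $0<s<s_0$.
\end{corollary}

The existence of a density alone excludes no value $s>1$: the line with the metric $|x-y|^{1/s}$ has density $2^{1-s}$ everywhere. A proof must therefore use that the density equals $1$, which forces small balls to have almost the largest measure among sets of their diameter. We draw two consequences from this property.
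\begin{enumerate}
\item A thin annulus around a sphere of radius $r$ cannot be split into two sets of diameter at most $2r$ (Lemma \ref{l:split}). This uses $s>1$, and it produces two pairs of nearly antipodal points in a special position.
\item Up to small errors, the union of two balls of radius $\rho$ whose centers are at distance $2u\le2\rho$ has measure at least $\rho^s+u^s$, where a single ball has measure $\rho^s$ (Lemma \ref{l:union}). This allows us to use balls which overlap.
\end{enumerate}
We then place balls at the four points and at the center of the annulus, and compare their mass with the diameter of their union. This leads to a maximization problem in two variables, whose value is $\kappa_s$.

Comparing disjoint balls with the diameter of their union goes back to Besicovitch \cite{Bes38} and to Preiss and Ti\v{s}er \cite{PT}. De Lellis, Glaudo, Massaccesi and Vittone \cite{DGMV} developed it, for $s=1$, into an optimization over finite configurations and their radii, and our last step is an argument of that kind. Finding an antipodal point by moving mass across a sphere is the idea of Marstrand's reflection lemma \cite{Mar61}. The functions used for (2) satisfy the inequality that appears in Isbell's construction of the injective hull \cite{Isb}.

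We do not settle the whole interval $(1,2)$. In Section \ref{s:limits} we show that our final inequality gives nothing for $s\ge s_0$, and that the bound of Theorem \ref{t:main} has the correct order as $s\downarrow1$.

\section{Extremal measures and the optimization problem}\label{s:statements}

From now on $1<s\le\frac32$. We write $t_+:=\max\{t,0\}$, and we agree that $B_0(p)=\emptyset$ and $\diam\emptyset=0$.

\subsection{Extremal measures}
The following definition records, at a single scale, all that we use about Hausdorff measures.

\begin{definition}\label{d:extremal}
Let $\eps>0$ and let $(X,d)$ be a metric space with a distinguished point $O$. A finite Borel measure $\mu$ on $X$ is \emph{$(s,\eps)$-extremal} if
\begin{itemize}
\item[(A)] $\mu(U)\le\big(\frac12\diam U\big)^s+\eps$ for every Borel set $U$ with $\diam U\le5$;
\item[(B)] $\mu(B_r(p))\ge r^s-\eps$ for every $p\in B_2(O)$ and every $0\le r\le\frac32$.
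\end{itemize}
\end{definition}

\begin{proposition}\label{p:reduction}
Let $0<\eps<1$. If no pointed metric space carries an $(s,\eps)$-extremal measure, then $\bar\sigma(s)\le1-\frac\eps2$.
\end{proposition}

The proof is given in Section \ref{s:reduction}. The geometric part of the paper is the next statement, which is proved in Sections \ref{s:antipodal}--\ref{s:packing}.

\begin{theorem}\label{t:packing}
Let $0<a\le\frac12$ and $0<\eps\le\frac14(s-1)a^2$. If an $(s,\eps)$-extremal measure exists, then there is $\rho\in[\frac12,1]$ such that
\begin{equation}\label{e:packing}
3\rho^s+2(1-\rho-a)_+^s\le(1+\rho+a)^s+5\eps+\frac{2\eps}{a}.
\end{equation}
\end{theorem}

\subsection{The optimization problem}
Without the error terms, and with $v=1-\rho$, inequality \eqref{e:packing} reads $3\rho^s+2v^s\le(2\rho+v)^s$. The next lemma decides when this is possible.

\begin{lemma}\label{l:holder}
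For all $\rho,v\ge0$,
\begin{equation}\label{e:holder}
2\rho+v\le\kappa_s\,(3\rho^s+2v^s)^{1/s},
\end{equation}
with equality if $v=(\frac34)^{q-1}\rho$. Moreover $\frac{10}7<s_0<\frac32$, and $\kappa_s<1$ if and only if $s<s_0$.
\end{lemma}

\begin{proof}
Apply H\"older's inequality to the vectors $(3^{1/s}\rho,\,2^{1/s}v)$ and $(2\cdot3^{-1/s},\,2^{-1/s})$. Since $q/s=q-1$, the $\ell^q$ norm of the second one is $\kappa_s$. Equality holds when $(\rho^s,v^s)$ is proportional to $((\frac23)^q,(\frac12)^q)$, that is, when $v=(\frac34)^{q-1}\rho$.

The function $g(q):=3(\frac23)^q+2(\frac12)^q$ is strictly decreasing, and $q$ is a strictly decreasing function of $s$. The values $s=\frac32$ and $s=\frac{10}7$ correspond to $q=3$ and $q=\frac{10}3$, where
\[
g(3)=\tfrac89+\tfrac14>1,\qquad
g(\tfrac{10}3)=\tfrac89\big(\tfrac23\big)^{1/3}+\tfrac14\big(\tfrac12\big)^{1/3}<\tfrac89\cdot\tfrac78+\tfrac14\cdot\tfrac45<1 .
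\]
The remaining claims follow.
\end{proof}

Numerically, $g(q)=1$ at $q=3.278\ldots$, which gives the value of $s_0$ stated above. We can now deduce our main result.

\begin{proof}[Proof of Theorem \ref{t:main}]
Fix $1<s<s_0$ and set
\[
a:=\frac{1-\kappa_s}{2}\in\big(0,\tfrac12\big),\qquad
\eps:=\frac{(s-1)a^2}{4}=\frac{(s-1)(1-\kappa_s)^2}{16}.
\]
By Proposition \ref{p:reduction} it suffices to show that there is no $(s,\eps)$-extremal measure. Suppose that there is one. Let $\rho$ be given by Theorem \ref{t:packing} and set $v:=(1-\rho-a)_+$. Since $\eps\le a^2/8$, we have
\[
5\eps+\frac{2\eps}a\le\frac{5a^2}8+\frac a4<a .
\]
Moreover $(t+a)^s\ge t^s+a$ for $t\ge1$. Hence \eqref{e:packing} gives $3\rho^s+2v^s\le(1+\rho+2a)^s$, and by \eqref{e:holder}
\[
1+\rho-a\le2\rho+v\le\kappa_s(1+\rho+2a).
\]
Therefore $(1-\kappa_s)(1+\rho)\le a+2\kappa_sa<3a=\frac32(1-\kappa_s)$. This contradicts $\rho\ge\frac12$.
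\end{proof}

\section{Antipodal pairs in thin annuli}\label{s:antipodal}

In this section $a$ and $\eps$ are as in Theorem \ref{t:packing}, $\mu$ is $(s,\eps)$-extremal, and
\[
A:=\{z\in X:\ 1-a\le d(O,z)<1+a\}.
\]
We first show that $A$ has no two-piece partition of the kind that appears in Borsuk's problem.

\begin{lemma}\label{l:split}
The annulus $A$ is not the union of two Borel sets of diameter at most $2$.
\end{lemma}

\begin{proof}
Assume that $A=A_1\cup A_2$ with $\diam A_i\le2$, and set $U_i:=B_{1-a}(O)\cup A_i$. A point of $B_{1-a}(O)$ is at distance less than $2$ from every point of $B_{1+a}(O)$. Thus $\diam U_i\le2$, and (A) gives $\mu(U_i)\le1+\eps$. The union of $U_1$ and $U_2$ is $B_{1+a}(O)$, and their intersection contains $B_{1-a}(O)$. By (B),
\[
2+2\eps\ge\mu(U_1\cup U_2)+\mu(U_1\cap U_2)\ge(1+a)^s+(1-a)^s-2\eps .
\]
The function $\varphi(t):=(1+t)^s+(1-t)^s-2$ satisfies $\varphi(0)=\varphi'(0)=0$. Since $t\mapsto t^{s-2}$ is convex, $\varphi''\ge2s(s-1)$ on $[0,1)$. We conclude that $4\eps\ge\varphi(a)\ge s(s-1)a^2$, which contradicts $4\eps\le(s-1)a^2$.
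\end{proof}

Using the lemma twice, we find the configuration on which the proof is based.

\begin{lemma}\label{l:four}
There are points $y,y',w,w'\in A$ and a number $u\in[0,\frac12]$ such that $d(y,w)\ge2u$, while each of the other five distances between these points is at least $2(1-u)$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:split} we have $\diam A>2$, so there are $y,y'\in A$ with $d(y,y')>2$. The two Borel sets
\[
\{z\in A:\ d(z,y)\le d(z,y')\}\qquad\text{and}\qquad\{z\in A:\ d(z,y')\le d(z,y)\}
\]
cover $A$. By Lemma \ref{l:split} again, one of them has diameter larger than $2$. After exchanging $y$ and $y'$ if necessary, it is the first one. Choose two of its points $w,w'$ with $d(w,w')>2$, labeled so that
\[
t:=d(y,w)\le d(y,w').
\]
The point $w$ may coincide with $y$. The triangle inequality gives $d(y,w')>2-t$ and $d(y',w)>2-t$. Both $w$ and $w'$ are at least as far from $y'$ as from $y$. Consequently
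\[
d(y',w')\ge d(y,w')\ge\max\{t,2-t\},\qquad d(y',w)\ge\max\{t,2-t\}.
\]
Set $u:=\frac12\min\{t,1\}$. Then $t\ge2u$ and $\max\{t,2-t\}\ge2(1-u)$. The two remaining distances, $d(y,y')$ and $d(w,w')$, are larger than $2$.
\end{proof}

\section{The measure of the union of two balls}\label{s:union}

If two points are at distance $2u$, the balls of radius $u$ around them are disjoint, so the second ball adds mass about $u^s$ to the first. The next lemma says that this gain persists when both radii increase.

\begin{lemma}\label{l:union}
Let $\mu$ be $(s,\eps)$-extremal and let $0\le u\le\rho\le1$. Assume that $p_1,p_2\in B_2(O)$ satisfy $d(p_1,p_2)\ge2u$. Then, for every $a>0$,
\begin{equation}\label{e:union}
\mu\big(B_\rho(p_1)\cup B_\rho(p_2)\big)\ge\rho^s+(u-a)_+^s-\eps-\frac{2\eps}{a}.
\end{equation}
\end{lemma}

\begin{proof}
Write $d_i:=d(\cdot,p_i)$ and $\psi(t):=\max\{-a,\min\{t,a\}\}$. The function $\psi$ is odd, nondecreasing and $1$-Lipschitz. Define
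\[
f_1:=d_1+\psi(d_2-d_1),\qquad f_2:=d_2+\psi(d_1-d_2).
\]
These functions are continuous, their values lie between those of $d_1$ and $d_2$, and $f_1+f_2=d_1+d_2$. We will estimate from both sides the quantity
\[
D:=\sum_{i=1}^2\int_0^\rho\Big(\mu(B_r(p_i))-\mu(\{f_i<r\})\Big)\,dr .
\]

\medskip\noindent\textbf{Step 1:} The set $\{f_i<r\}$ has diameter at most $2r$.

By symmetry we may take $i=1$. It suffices to prove that
\begin{equation}\label{e:admissible}
f_1(z)+f_1(z')\ge d(z,z')\qquad\text{for all }z,z'\in X.
\end{equation}
Set $h:=d_2(z)-d_1(z)$ and $h':=d_2(z')-d_1(z')$. If $h+h'\ge0$, then $\psi(h)\ge\psi(-h')=-\psi(h')$, and therefore
\[
f_1(z)+f_1(z')\ge d_1(z)+d_1(z').
\]
If $h+h'<0$, then $\psi(-h')-\psi(h)\le-h'-h$. This means that $\psi(h)+\psi(h')\ge h+h'$, and therefore
\[
f_1(z)+f_1(z')\ge d_2(z)+d_2(z').
\]
In both cases \eqref{e:admissible} follows from the triangle inequality.

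\medskip\noindent\textbf{Step 2:} Let $\ell:=(u-\frac a2)_+$. If $0<r\le\ell$, then $\{f_i<r\}\subset B_{(r-a)_+}(p_i)$.

Again take $i=1$, and recall that $d_1+d_2\ge2u$ everywhere. At a point where $|d_1-d_2|<a$ we have
\[
f_1=d_2\ge\tfrac12(d_1+d_2-a)\ge u-\tfrac a2 .
\]
At a point where $d_1-d_2\ge a$ we have
\[
f_1=d_1-a\ge\tfrac12(d_1+d_2+a)-a\ge u-\tfrac a2 .
\]
Hence $f_1(z)<r\le u-\frac a2$ forces $d_2(z)-d_1(z)\ge a$. In that case $d_1(z)=f_1(z)-a<r-a$.

\medskip\noindent\textbf{Step 3:} Lower bound for $D$.

By (B) we have $\mu(B_r(p_i))\ge r^s-\eps$ for $0<r\le\rho$. By (A) and the previous steps,
\[
\mu(\{f_i<r\})\le
\begin{cases}
(r-a)_+^s+\eps&\text{if }0<r\le\ell,\\
r^s+\eps&\text{if }\ell<r\le\rho.
\end{cases}
\]
Since $\rho\le1$, it follows that
\begin{equation}\label{e:lower}
D\ge2\int_0^\ell\big(r^s-(r-a)_+^s\big)\,dr-4\eps
=2\int_{\ell-a}^{\ell}r_+^s\,dr-4\eps
\ge2a\,(u-a)_+^s-4\eps .
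\end{equation}
The last step is Jensen's inequality for the convex function $r\mapsto r_+^s$, together with the identity $(\ell-\frac a2)_+=(u-a)_+$.

\medskip\noindent\textbf{Step 4:} Upper bound for $D$ and conclusion.

Let $G(t):=(\rho-t)_+$. By Fubini's theorem,
\[
D=\int_X\big(G(d_1)+G(d_2)-G(f_1)-G(f_2)\big)\,d\mu .
\]
The integrand is at most $a$ everywhere. Indeed, at a point where $d_1\le d_2$ we have $d_1\le f_1\le d_1+a$ and $f_2\le d_2$, so that $G(d_1)-G(f_1)\le a$ and $G(d_2)-G(f_2)\le0$. The case $d_2\le d_1$ is symmetric.

If $d_1$ and $d_2$ are both smaller than $\rho$, or both at least $\rho$, then $G$ is affine on the interval between them. At such points the integrand vanishes, because $f_1$ and $f_2$ lie in that interval and $f_1+f_2=d_1+d_2$. Thus $D\le a\,\mu(\Delta)$, where $\Delta$ is the symmetric difference of $B_\rho(p_1)$ and $B_\rho(p_2)$. With \eqref{e:lower} we obtain
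\[
\mu(\Delta)\ge2(u-a)_+^s-\frac{4\eps}a .
\]
Finally,
\[
2\mu\big(B_\rho(p_1)\cup B_\rho(p_2)\big)=\mu(B_\rho(p_1))+\mu(B_\rho(p_2))+\mu(\Delta),
\]
and \eqref{e:union} follows from (B).
\end{proof}

\section{Proof of Theorem \ref{t:packing}}\label{s:packing}

Let $\mu$ be $(s,\eps)$-extremal and let $y,y',w,w'$ and $u$ be given by Lemma \ref{l:four}. The four points belong to $A\subset B_2(O)$. Set
\[
\rho:=1-u\in[\tfrac12,1],\qquad v:=(u-a)_+=(1-\rho-a)_+,
\]
and consider the sets
\[
B_\rho(y)\cup B_\rho(w),\qquad B_\rho(y'),\qquad B_\rho(w'),\qquad B_v(O).
\]
The first three are pairwise disjoint, since every distance between the four points, except possibly $d(y,w)$, is at least $2\rho$. The last one is disjoint from the others: either it is empty, or $v+\rho=1-a$, and the four points are at distance at least $1-a$ from $O$.

Let $U$ be the union of the four sets. We apply Lemma \ref{l:union} to the first set, which is allowed because $u\le\rho$ and $d(y,w)\ge2u$. For the other three we use (B). This gives
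\[
\mu(U)\ge\Big(\rho^s+v^s-\eps-\frac{2\eps}a\Big)+2(\rho^s-\eps)+(v^s-\eps)
=3\rho^s+2v^s-4\eps-\frac{2\eps}a .
\]
On the other hand $U\subset B_{1+\rho+a}(O)$, so $\diam U\le2(1+\rho+a)\le5$. By (A),
\[
\mu(U)\le(1+\rho+a)^s+\eps .
\]
The two estimates together give \eqref{e:packing}.\qed

\section{Proof of Proposition \ref{p:reduction}}\label{s:reduction}

We recall two standard density theorems, see \cite[2.10.18 and 2.10.19]{Fed}.

\begin{lemma}\label{l:federer}
Let $(E,d)$ be a metric space with $\Hs(E)<\infty$.
\begin{enumerate}
\item For $\Hs$-a.e. $x\in E$,
\[
\lim_{\delta\downarrow0}\,\sup\Big\{\frac{\Hs(U)}{(\diam U)^s}:\ x\in U\subset E,\ 0<\diam U<\delta\Big\}\le1 .
\]
\item If $K\subset E$ is a Borel set, then $\Hs(B_r(x)\setminus K)=o(r^s)$ as $r\downarrow0$, for $\Hs$-a.e. $x\in K$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p:reduction}]
Set $\sigma:=1-\frac\eps2$ and assume that $\bar\sigma(s)>\sigma$. We will construct an $(s,\eps)$-extremal measure. There is a set $E$ with $\Hs(E)<\infty$ such that $\{x\in E:\Theta^s_*(E,x)>\sigma\}$ is not $\Hs$-null. Hausdorff measure depends only on the induced metric, so we may take $E$ itself as the ambient space.

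\medskip\noindent\textbf{Step 1:} A closed set with uniform estimates.

For $\delta>0$, let $K_\delta$ be the set of points $x\in E$ such that
\begin{itemize}
\item[(i)] $\Hs(U)\le(1+\frac\eps4)(\diam U)^s$ for every Borel set $U\ni x$ with $\diam U<\delta$;
\item[(ii)] $\Hs(B_r(x))\ge\sigma(2r)^s$ for every $0<r<\delta$.
\end{itemize}
The set $K_\delta$ is closed. To see this, let $x_j\in K_\delta$ converge to $x$. Property (i) at $x$ follows from (i) for the sets $U\cup\{x_j\}$, whose diameters converge to $\diam U$. Property (ii) follows from the inclusion $B_{r-d(x,x_j)}(x_j)\subset B_r(x)$.

By Lemma \ref{l:federer}(1), almost every point with $\Theta^s_*(E,x)>\sigma$ belongs to $K_{1/n}$ for some integer $n$. We may therefore fix $\delta$ so that $K:=K_\delta$ has positive measure. By Lemma \ref{l:federer}(2), there is a point $O\in K$ with
\begin{equation}\label{e:density-point}
\Hs(B_r(O)\setminus K)=o(r^s)\qquad\text{as }r\downarrow0 .
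\end{equation}

\medskip\noindent\textbf{Step 2:} Rescaling.

For $0<\lambda<\delta/5$, equip $K$ with the metric $d/\lambda$, the point $O$, and the measure
\[
\mu_\lambda(U):=(2\lambda)^{-s}\Hs(U),\qquad U\subset K\text{ Borel}.
\]
Here $\Hs$ is computed in the original metric, while all balls and diameters below refer to $d/\lambda$. If $\diam U\le5$, then (i) and $(\frac52)^s\le(\frac52)^{3/2}<4$ give
\[
\mu_\lambda(U)\le\big(1+\tfrac\eps4\big)\big(\tfrac12\diam U\big)^s\le\big(\tfrac12\diam U\big)^s+\eps .
\]
This is (A). Next let $p\in K\cap B_2(O)$ and $0\le r\le\frac32$. Then $B_r(p)\subset B_4(O)$, so (ii) and \eqref{e:density-point} give
\[
\mu_\lambda(K\cap B_r(p))\ge\sigma r^s-o(1)\ge r^s-\big(\tfrac32\big)^{3/2}\,\frac\eps2-o(1)\qquad\text{as }\lambda\downarrow0,
\]
uniformly in $p$ and $r$. Since $(\frac32)^{3/2}<2$, property (B) holds when $\lambda$ is small enough.
\end{proof}

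\section{Examples and limits of the method}\label{s:limits}

\subsection{Dimensions close to $1$}
Equip $[0,1]$ with the metric $|x-y|^{1/s}$. Then $\Hs$ is the Lebesgue measure, and a small ball of radius $r$ around an interior point has measure $2r^s$. Hence $\bar\sigma(s)\ge2^{1-s}$. Since $\kappa_s\to\frac23$ as $s\downarrow1$, Theorem \ref{t:main} gives
\[
\Big(\frac1{288}-o(1)\Big)(s-1)\le1-\bar\sigma(s)\le(s-1)\log2\qquad\text{as }s\downarrow1 .
\]
The linear order in $s-1$ is therefore correct. We have not tried to optimize the constant.

\subsection{Dimensions $s\ge s_0$}
For every $u\in(0,\frac12]$ the distances in Lemma \ref{l:four} are attained in a metric space with five points. Place $O$ at distance $1$ from $y,y',w,w'$ and set
\[
\begin{gathered}
d(y,y')=d(w,w')=2,\qquad d(y,w)=2u,\\
d(y,w')=d(y',w)=d(y',w')=2-2u .
\end{gathered}
\]
All triangle inequalities hold, and both $w$ and $w'$ are at least as far from $y'$ as from $y$. Now let $\rho=1-u$, and choose $u$ so that $u/\rho=(\frac34)^{q-1}$. Equality holds in \eqref{e:holder} with $v=u$. For $s\ge s_0$ we have $\kappa_s\ge1$, and so
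\[
3\rho^s+2u^s\le(1+\rho)^s .
\]
Thus the sets used in Section \ref{s:packing} yield no contradiction when $s\ge s_0$.

A larger range might be reached by applying Lemma \ref{l:split} to more partitions, or to annuli around several centers. The range cannot include $s=2$, because Bate's example \cite{Bat} shows that $\bar\sigma(2)=1$. We do not know whether $\bar\sigma(s)<1$ for $s_0\le s<2$.

\end{document}
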